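\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\Cal}[1]{\mathcal{#1}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\co}{\colon}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\cc}{cc}

\newtheorem{thm}{Theorem}[section]
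\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\title[Twisted characters of local shtukas]{Twisted characters of local shtukas,\\ and the Bernstein center in twisted endoscopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute, at elliptic elements, the effect of the Hecke operators of Fargues--Scholze on characters twisted by a pinned automorphism of a quasi-split $p$-adic group. We use this to prove a weak form of Haines's $\fZ$-transfer conjecture, which generalizes the base change fundamental lemma for central elements to arbitrary level and to twisted endoscopy. For an adjoint group, the result says that the transfer of $z*f$ depends only on the transfer of $f$ and on the restriction of $z$ to endoscopic parameters. There is no condition on $p$ or on the depth. We deduce a twisted version of Hansen's theorem on the stable Bernstein center, and a criterion in terms of $L$-parameters for twisted endoscopic descent, for example from $E_6$ to $F_4$.
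\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
This paper does two things.
\begin{enumerate}
\item It computes \emph{twisted} characters of the cohomology of moduli spaces of local shtukas.
\item It uses the answer to control how the Bernstein center interacts with twisted endoscopic transfer.
\end{enumerate}

Let $E/F$ be an unramified extension of local fields. The base change fundamental lemma for parahoric Hecke algebras says that a central element $z$ of such an algebra over $E$ has the same stable orbital integrals as its base change $b(z)$ over $F$. It is due to Haines \cite{Haines09} in characteristic zero. In positive characteristic, Feng \cite{Feng} proved a case of it for $\GL_n$ by computing traces on the cohomology of shtukas, following Ng\^{o} \cite{Ngo06}. Bartling--Ito \cite{BI} have since treated all unramified groups.

The units of the two Hecke algebras match, so the lemma says that one matching pair of functions remains a matching pair after convolution with $z$ and $b(z)$. Haines \cite{Haines14} conjectured that this holds for \emph{every} matching pair, and for every twisted endoscopic transfer. This is his $\fZ$-transfer conjecture. It is what the Langlands--Kottwitz method requires at places of arbitrarily bad reduction. The work of Fargues--Scholze \cite{FS} supplies the central elements needed to state it unconditionally.

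The conjecture predicts two things.
\begin{enumerate}
\item[(a)] The transfer of $z*f$ is determined by $b(z)$ and the transfer of $f$.
\item[(b)] The resulting operator on transfers is the one that Fargues--Scholze attach to $b(z)$ on the endoscopic group.
\end{enumerate}
Part (a) is already substantial. For the trivial endoscopic datum of an untwisted group, it is Hansen's theorem \cite{Hansen} that excursion operators lie in the stable Bernstein center. In general it includes the statement that endoscopic lifts have endoscopic parameters. Our subject is (a). \emph{We do not prove \textup{(b)}}, so the full conjecture is not settled here.

\subsection{The idea of the proof}
Let $\theta$ be a pinned automorphism of $G$. A representation $V$ of $\wh G\rtimes\langle\theta\rangle$ defines a Hecke operator $T_V$ on representations of $G(F)\rtimes\langle\theta\rangle$. It is built from the cohomology of local shtukas, and it preserves Fargues--Scholze parameters. We compute its effect on twisted characters in two ways.

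The first computation uses the Lefschetz--Verdier formula. An elliptic element $\delta\in G(F)\theta$ in general position has finitely many fixed points on a Schubert variety. Each of them produces a stable conjugate $\delta_\lambda$ of $\delta$, and we find
\begin{equation}\label{intro formula}
\Theta_{T_V\Pi}(\delta)=\sum_{\lambda}\Tr(\theta,V_\lambda)\,\Theta_\Pi(\delta_\lambda).
\end{equation}
A transfer from the endoscopic group defined by $\wt s\in\wh G\theta$ is an eigenfunction of the operator on the right, with eigenvalue $\Tr(\wt s,V)$. Only finitely many systems of eigenvalues occur. Hence the projection onto one eigenspace is a linear combination of Hecke operators, and so it preserves parameters.

The second computation uses the spectral action. On representations with parameter $\varphi$, the effect of $T_V$ on characters depends only on the restriction of $V$ to the centralizer of $\varphi$ in $\wh G\rtimes\langle\theta\rangle$. Comparing the two computations, the eigenvalue $\wt s$ can occur only if a conjugate of $\wt s$ centralizes $\varphi$.

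These statements concern elliptic elements. We pass to arbitrary functions by parabolic induction, using the spectral transfer theorem of M{\oe}glin--Waldspurger.

\subsection{Statement of the $\fZ$-transfer conjecture}\label{sec: conjecture}

\subsubsection{Twisted groups}
Let $F$ be a finite extension of $\Q_p$, with Weil group $W_F$ and absolute Galois group $\Gamma$. Let $G$ be a quasi-split connected reductive group over $F$ with center $Z$. Let $\theta$ be an automorphism of finite order $n$ that preserves an $F$-pinning with maximal torus $T$. We allow $\theta=1$, and we allow $p$ to divide $n$. Put
\[
G^+=G\rtimes\langle\theta\rangle,\qquad \wt G=G\theta,\qquad \wh G^+=\wh G\rtimes\langle\theta\rangle .
\]
Here $\theta$ acts on $\wh G$ by the pinned automorphism that induces $\theta$ on $X^*(\wh T)=X_*(T)$. This is the inverse of the automorphism called $\wh\theta$ in \cite{KS}. It commutes with $W_F$, so $\wh G^+$ acts on ${}^LG$ by conjugation.

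\subsubsection{The spectral Bernstein center}
Let $\fZ(G)$ be the ring of regular functions on the space of conjugacy classes of semisimple parameters $W_F\to{}^LG$. Fargues--Scholze attach such a parameter $\varphi_\pi$ to each irreducible smooth representation $\pi$ of $G(F)$. They also construct a map from $\fZ(G)$ to the Bernstein center, under which $z$ acts on $\pi$ by $z(\varphi_\pi)$. Thus $\fZ(G)$ acts on $C_c^\infty(\wt G(F))$ by left convolution.

We use complex coefficients and the positive square root of $q$. By Scholze \cite[Theorem 1.1]{Sch}, $\varphi_\pi$ does not depend on the prime $\ell\ne p$ or on the isomorphism $\CC\cong\ol\Q_\ell$ used to define it.

\subsubsection{Endoscopic data}
Let $\wt s\in\wh G\theta$ be semisimple, with centralizer $\wh G_{\wt s}$ in $\wh G$. An \emph{endoscopic datum $\bH$ attached to $\wt s$} is a subgroup $\Cal H\subset{}^LG$ that is centralized by $\wt s$ and is a split extension of $W_F$ by $\wh G_{\wt s}^{\circ}$. Up to equivalence these are the endoscopic data of \cite{KS} for $(G,\theta)$ and the trivial character of $G(F)$, with $\wt s^{-1}$ in the role of $s\wh\theta$. If $\wh G_{\wt s}$ is connected, at most one datum is attached to $\wt s$.

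The datum defines a quasi-split group $H$. Functions and characters ``on $\bH$'' are those on an auxiliary $z$-extension of $H$, with the usual central character. Every $f\in C_c^\infty(\wt G(F))$ has a transfer to $\bH$ \cite[I.2]{MW}, and we write $f^{\bH}$ for its collection of stable orbital integrals.

We use the version of the transfer factor \cite{KS12} that matches the normalization of class field theory in \cite{FS}. Thus, when $G$ is a torus, a character of $\bH$ with parameter $\varphi\co W_F\to\Cal H$ transfers to a twisted character with parameter $\varphi$.

\subsubsection{Formulation of the conjecture}
For $z\in\fZ(G)$, let $b(z)$ be its restriction to parameters with values in $\Cal H$. By \cite{FS} and \cite{Hansen}, $b(z)$ acts on stable orbital integrals on $\bH$.

\begin{conj}[Haines {\cite[\S6.2]{Haines14}}]\label{conj}
We have $(z*f)^{\bH}=b(z)*f^{\bH}$ for all $z\in\fZ(G)$ and $f\in C_c^\infty(\wt G(F))$.
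\end{conj}

The base change fundamental lemma is the case where $G$ is an unramified restriction of scalars, $\theta$ is the Frobenius, $\wt s=\theta$, and $f$ is the unit of a parahoric Hecke algebra.

\subsection{Statement of results}

\begin{thm}\label{main}
Let $\wt s\in\wh G\theta$ be semisimple, and let $z\in\fZ(G)$ and $f\in C_c^\infty(\wt G(F))$. Assume one of the following:
\begin{enumerate}
\item $f^{\bH}=0$ for every datum $\bH$ attached to $\wt s$;
\item $z$ vanishes at every semisimple parameter centralized by $\wt s$.
\end{enumerate}
Then $(z*f)^{\bH}=0$ for every datum $\bH$ attached to $\wt s$.
\end{thm}

A condition on the center makes the datum unique, and we obtain (a).

\begin{cor}\label{cor action}
Assume that $Z$ and $Z^\theta$ are connected, for example that $G$ is adjoint. Let $\bH$ be any endoscopic datum. There is a unique action of the ring $b(\fZ(G))$ on the space of transfers $f^{\bH}$ such that
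\[
(z*f)^{\bH}=b(z)\cdot f^{\bH}.
\]
Moreover, if $\pi$ occurs in the transfer of a stable tempered virtual character of $\bH$, then a conjugate of $\varphi_\pi$ takes values in $\Cal H$.
\end{cor}

Call $f$ \emph{unstable} if its stable twisted orbital integrals vanish at all strongly regular elements. The case $\wt s=\theta$ of the theorem is a twisted version of Hansen's theorem.

\begin{cor}\label{cor stable}
Assume that $T^\theta$ is connected, for example that $G$ is adjoint or simply connected. Then $\fZ(G)$ preserves the space of unstable functions on $\wt G(F)$.
\end{cor}

For parameters with the smallest possible centralizer, the last assertion of Corollary \ref{cor action} has a converse.

\begin{cor}\label{cor descent}
Assume that $Z$ and $Z^\theta$ are connected. Let $\pi$ be a $\theta$-stable square-integrable representation such that the centralizer of $\varphi_\pi$ in $\wh G$ is $Z(\wh G)^\Gamma$. For an elliptic datum $\bH$, the following are equivalent.
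\begin{enumerate}
\item The twisted character of $\pi$ is the transfer of a stable tempered virtual character of $\bH$.
\item A conjugate of $\varphi_\pi$ takes values in $\Cal H$.
\end{enumerate}
Exactly one elliptic datum, up to equivalence, has these properties.
\end{cor}

\begin{example}
Let $G$ be split adjoint of type $E_6$, let $\theta$ be the pinned involution, and let $\pi$ be as in Corollary \ref{cor descent}. Then $\pi$ is a twisted endoscopic lift from $F_4$ if and only if $\varphi_\pi$ is conjugate into $F_4(\CC)$. The same holds for triality and $G_2$. These are analogues of the division of self-dual representations of $\GL_N$ into symplectic and orthogonal ones, and they include $p=2,3,5$.
\end{example}

\begin{remark}
What remains of Conjecture \ref{conj} is to identify the action in Corollary \ref{cor action} with the action defined by $\Bun_H$. Our argument uses only $\Bun_G$, and it does not give that identification. We also do not treat twisting by a nontrivial character of $G(F)$.
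\end{remark}

\subsubsection{Related work}
For $\theta=1$, formula \eqref{intro formula} is due to Hansen--Kaletha--Weinstein \cite{HKW}, and our proof uses their formalism and follows their strategy. Their computation of local terms specializes to an automorphism of order prime to $p$. The coset $G\theta$ has no such elements when $p\mid n$, and \S\ref{sec: local terms} supplies the additional argument.

The idea of deducing stability from Hecke operators is due to Fu \cite{Fu}. Kazhdan--Varshavsky \cite{KV} extended it to an endoscopic decomposition of the packets of elliptic parameters. Hansen \cite{Hansen} proved the case $\theta=1$, $\wt s=1$ of Theorem \ref{main}; see also Varma \cite{Varma}. Sections \ref{sec: spectral} and \ref{sec: proofs} adapt these ideas to twisted groups and arbitrary parameters.

For base change, identities of the type in Conjecture \ref{conj} have been proved for principal series blocks by S.~Li \cite{Li}, and in depth zero over local function fields by Jiang \cite{Jiang}. The Fargues--Scholze parametrization has been compared with the endoscopic classification of unitary and orthogonal groups in \cite{DvHKZ}. Cotner--Feng \cite{CF} compare it with Kaletha's parametrization when $p$ does not divide the order of the Weyl group. We use none of these comparisons.

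\subsection{Summary of the paper}
In \S\ref{sec: background} we recall Hecke operators and characteristic classes. In \S\ref{sec: local terms} we compute the twisted local terms of Satake sheaves, and in \S\ref{sec: formula} we prove \eqref{intro formula}. In \S\ref{sec: spectral} we compare that formula with the spectral action. In \S\ref{sec: proofs} we deduce Theorem \ref{main} and its corollaries.

\section{Notation}

We keep the notation of \S\ref{sec: conjecture}, and add the following.
\begin{itemize}
\item $C$ is the completion of $\ol F$, and $*=\Spd C$. We fix a uniformizer $\xi$ of $B_{\mathrm{dR}}^+(C)$.
\item $W$ is the absolute Weyl group, and $2\rho$ is the sum of the positive roots.
\item We put
\[
Y=\ker\bigl(X_*(T)^\theta\to\pi_1(G)_\Gamma\bigr),\qquad
\wh Y=\Hom(Y,\CC^\times)=\wh T\big/(1-\theta)\wh T\cdot Z(\wh G)^\Gamma .
\]
The group $W^\theta$ acts on both. For $\lambda\in Y$ the integer $\langle2\rho,\lambda\rangle$ is even, because its parity factors through $\pi_1(G)_\Gamma$.
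\item $\Cal R$ is the category of finite-dimensional algebraic representations of $\wh G^+/Z(\wh G)^\Gamma$, and $R=K_0(\Cal R)\otimes\CC$. The $\theta$-fixed weights of an object of $\Cal R$ lie in $Y$.
\item If $\Pi$ is a finite length representation of $G^+(F)$, then $\Theta_\Pi$ is its character restricted to $\wt G(F)$. It is a locally constant function on the regular set \cite{Clozel}.
\item $D(\wt G)$ is the span of these twisted characters. The irreducible $\theta$-stable representations $\pi$ of $G(F)$ give a basis, up to scalars. We write $D(\wt G)_\varphi$ for the span of those with $\varphi_\pi=\varphi$.
\end{itemize}
Thus $D(\wt G)=\bigoplus_\varphi D(\wt G)_\varphi$, and
\begin{equation}\label{center acts}
\Theta(z*f)=z(\varphi)\,\Theta(f)\qquad\text{for }\Theta\in D(\wt G)_\varphi .
\end{equation}

\section{Hecke operators and characteristic classes}\label{sec: background}

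\subsection{Hecke operators}
Let $\Gr$ be the $B_{\mathrm{dR}}^+$-affine Grassmannian of $G$ over $*$, with semi-infinite orbits $S_\lambda$. Geometric Satake attaches a sheaf $\Cal S_V$ to a representation $V$ of $\wh G$, and
\begin{equation}\label{weights}
R\Gamma_c(S_\lambda,\Cal S_V)=V_\lambda[-\langle2\rho,\lambda\rangle].
\end{equation}
The identification of the Tannakian group with $\wh G$ is canonical \cite[VI.11]{FS}, so it is compatible with $\theta$. If $V$ is a representation of $\wh G^+$, then $\Cal S_V$ is $\theta$-equivariant and \eqref{weights} respects $\theta$. The Hecke operator attached to $V$ then acts on $\theta$-equivariant sheaves on $\Bun_G$.

Let $i\co[*/G(F)]\to\Bun_G$ be the open stratum of the trivial bundle. For a representation $\Pi$ of $G^+(F)$, let $T_V\Pi$ be the result of applying $i_!$, the Hecke operator, and $i^*$. It is a complex of representations of $G^+(F)$.

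\begin{thm}[{\cite[IX.2, IX.5, IX.7, X.1]{FS}}]\label{FS facts}
The following hold with $\ol\Q_\ell$-coefficients.
\begin{enumerate}
\item Hecke operators preserve compact objects and universally locally acyclic \textup{(ULA)} objects, and they commute with $\fZ(G)$.
\item The Hecke action extends canonically to an action of perfect complexes on $Z^1(W_F,\wh G)/\wh G$. The bundle attached to $V$ acts by the Hecke operator of $V$, and global functions act through $\fZ(G)$.
\item Parameters are compatible with normalized parabolic induction and the inclusions ${}^LM\subset{}^LG$.
\end{enumerate}
Hecke operators are also defined integrally, where they preserve ULA objects and commute with change of coefficients.
\end{thm}

By (1), if $\Pi$ has finite length then the total cohomology of $T_V\Pi$ is finitely generated and admissible, hence of finite length. We write $\Theta_{T_V\Pi}$ for the alternating sum of its twisted characters, and extend this linearly to $v\in R$. Again by (1), if $\Pi|_{G(F)}$ is irreducible with parameter $\varphi$, then
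\begin{equation}\label{preserves}
\Theta_{T_v\Pi}\in D(\wt G)_\varphi .
\end{equation}

\subsection{Characteristic classes}
Let $\Lambda$ be a ring killed by a power of $\ell$. All stacks and morphisms below are decent and fine in the sense of \cite[\S4.1]{HKW}. This applies to $\Bun_G$, its bounded Hecke stacks, and their quotients by finite groups.

A ULA complex $A$ on a stack $\Cal X$ has a characteristic class $\cc(A)\in H^0(\In\Cal X,K_{\In\Cal X})$. Here $\In\Cal X$ is the inertia stack and $K$ is the dualizing complex.

\begin{thm}[{\cite[\S\S4.3--4.6]{HKW}}]\label{HKW facts}
Characteristic classes have the following properties.
\begin{enumerate}
\item They commute with open restriction and proper pushforward.
\item For a locally pro-$p$ group $J$ and $\Cal X=[*/J]$, the class of an admissible complex is its trace distribution.
\item Let a cohomologically smooth group diamond $L$ act on a proper spatial diamond $Q$, and let $\Cal S$ be an equivariant ULA complex on $Q$. Given $\Cal X\to[*/L]$, put $\Cal Y=\Cal X\times_{[*/L]}[Q/L]$. Then $A\boxtimes\Cal S$ is ULA on $\Cal Y$.

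Suppose also that $\Fix=\{(g,x):gx=x\}\to L$ is finite \'etale over a conjugation-stable open subset $L'$. Then the local term $\loc_x(g,\Cal S)$ is a locally constant function on $\Fix|_{L'}$. Over $L'$, the class $\cc(A\boxtimes\Cal S)$ is this function times the pullback of $\cc(A)$ along the finite \'etale map $\In\Cal Y\to\In\Cal X$.
\end{enumerate}
\end{thm}

Part (3) combines the K\"unneth theorem of \cite[\S4.5]{HKW} with the description of $\cc(\Cal S)$ in \cite[\S4.6]{HKW}. We will apply it to a disconnected group $L$.

\section{Twisted local terms on the affine Grassmannian}\label{sec: local terms}

\subsection{Fixed points}

\begin{defn}
An element $\delta\in\wt G$ is \emph{very regular} if $\delta^n\in G$ is strongly regular semisimple.
\end{defn}

This is an open condition. It holds for $2\rho^\vee(x)\theta$ with $x$ generic, so the very regular locus is dense.

Over an algebraically closed field of characteristic zero, a very regular element is semisimple, hence conjugate into $T\theta$ \cite[Theorem 7.5]{St}. Such a conjugation identifies its centralizer in $G$ with $T^\theta$. Two such identifications differ by an element of $W^\theta$.

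Fix $V\in\Cal R$, and use an integral form of $\Cal S_V$ with coefficients reduced to $\Lambda$. Let $Q\subset\Gr$ be a $\theta$-stable finite union of Schubert varieties containing its support. Choose a jet group $L_m^+G$ through which $L^+G$ acts on $Q$, and put $L=L^+_mG\rtimes\langle\theta\rangle$. Let $L'\subset L_m^+G\cdot\theta$ be the open subset of elements that are very regular modulo $\xi$, and put $L'_T=L'\cap L_m^+T\cdot\theta$.

\begin{lemma}\label{fixed points}
The fixed points in $Q$ of an element of $L'_T$ are the points $\xi^\lambda\in Q$ with $\lambda\in X_*(T)^\theta$. The map $\Fix\to L$ is finite \'etale over $L'$.
\end{lemma}

\begin{proof}
For $g\in L'_T$, the element $g^n$ lies in $L^+_mT$ and has strongly regular reduction. Its fixed points are the points $\xi^\lambda$ \cite[\S5.1]{HKW}. Since $g\xi^\lambda=\xi^{\theta\lambda}$, the first assertion follows. Thus $\Fix$ is a finite disjoint union of sections over $L'_T$.

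The conjugation map $G\times T\theta\to\wt G$ is smooth and surjective over the very regular locus. Hence $L_m^+G\times L_T'\to L'$ is a $v$-cover. The property of being finite \'etale descends along it.
\end{proof}

\subsection{Computation of the local terms}
We need a result that allows automorphisms of order divisible by $p$.

\begin{lemma}\label{naive}
Let $X$ be the perfection of a projective scheme over $\ol\F_p$, and let $g$ be an automorphism of finite order. Suppose that some power $h$ of $g$ has order prime to $p$ and finitely many fixed points. Then
\[
\loc_x(g,A)=\Tr(g,A_x)
\]
for every $g$-equivariant constructible complex $A$ of finite Tor-dimension and every $x\in X^g$.
\end{lemma}

\begin{proof}
Replace $X$ by a finite type model on which $g$ acts. We use the following case of Varshavsky's theorem \cite[\S4]{Var}. Let $X'\subset X$ be a $g$-stable closed subscheme containing the fixed points of $g$. Suppose that all fixed points of $g$ on the normal cone $N_{X'}X$ lie in the zero section. Then the local terms of $A$ equal those of $A|_{X'}$.

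Take for $X'$ the \emph{scheme-theoretic} fixed locus of $h$, with ideal $I$. It is $g$-stable. Since $h$ has order prime to $p$, it acts semisimply on functions, and $I$ is locally generated by eigenfunctions with eigenvalue different from $1$. The action of $h$ on $\Cal O_X/I$ is trivial, so $h-1$ is invertible on $I/I^2$.

It follows that $h$ has no fixed point on $N_{X'}X$ outside the zero section. Neither does $g$, because $h$ is a power of $g$. The theorem therefore applies. Finally $X'$ is finite, so local terms on $X'$ are traces on stalks.
\end{proof}

\begin{prop}\label{local term}
For $g\in L'_T$ and $\lambda\in X_*(T)^\theta$ with $\xi^\lambda\in Q$, we have
\[
\loc_{\xi^\lambda}(g,\Cal S_V)=\Tr(\theta,V_\lambda).
\]
\end{prop}

\begin{proof}
If $\lambda\notin Y$, then $\Cal S_V$ vanishes on the component containing $\xi^\lambda$, and both sides are zero. So assume $\lambda\in Y$.

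The space $L'_T$ is an iterated affine bundle over a nonempty Zariski open subset of $T\theta$, so it is connected. By Theorem \ref{HKW facts}(3) it suffices to treat one $g$.

The question is over $C$, so we may use the split integral model of $G$, to which $\theta$ extends. Choose $\ol t\in T(\ol\F_p)$ such that $(\ol t\theta)^n$ is strongly regular. Let $t$ be its Teichm\"uller lift, and put $g=t\theta$. Then $g^n$ is an element of $T$ of order prime to $p$, with strongly regular reduction modulo $p$.

Consider the Beilinson--Drinfeld Grassmannian over $\Spd\Cal O_C$. The sheaf $\Cal S_V$ extends to an equivariant ULA sheaf on it \cite[VI.6]{FS}. The fixed locus of $g^n$, and hence that of $g$, is a disjoint union of sections. Local terms are therefore constant in this family. On the special fiber they agree with the local terms on the Witt vector Grassmannian, viewed as a perfect scheme. These two facts are the specialization results of \cite[\S5]{HKW}.

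On the special fiber Lemma \ref{naive} applies with $h=g^n$. So the local term is the trace of $g$ on the stalk of $\Cal S_V$ at the point $x_\lambda$ indexed by $\lambda$.

Let $j$ be the inclusion of $S_\lambda\cap Q$ in the special fiber of $Q$. Apply the Lefschetz--Verdier formula and Lemma \ref{naive} to $j_!j^*\Cal S_V$. The only fixed point in $S_\lambda$ is $x_\lambda$, so
\[
\Tr\bigl(g,(\Cal S_V)_{x_\lambda}\bigr)=\Tr\bigl(g,R\Gamma_c(S_\lambda,\Cal S_V)\bigr).
\]
The connected group $T$ acts trivially on this cohomology, so we may replace $g$ by $\theta$. The result now follows from \eqref{weights}, since $\langle2\rho,\lambda\rangle$ is even.
\end{proof}

\section{Calculation of twisted characters}\label{sec: formula}

\subsection{Modifications and stable conjugacy}\label{subsec: modifications}
Let $\delta\in\wt G(F)$ be very regular, with centralizer $S$ in $G$. It is \emph{elliptic} if the maximal split subtorus of $S$ is central in $G$. Let $\wt G_e$ be the set of very regular elliptic elements. It is open and dense in the regular elliptic set.

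Fix $\delta\in\wt G_e$ and an identification $X_*(S)=X_*(T)^\theta$ as in \S\ref{sec: local terms}. Ellipticity implies that $X_*(S)_\Gamma\to\pi_1(G)_\Gamma$ has finite kernel. So $Y$ maps into the torsion subgroup of $X_*(S)_\Gamma$, which is $H^1(F,S^\circ)$. By Kottwitz \cite{Kott}, $H^1(F,G)$ is the torsion subgroup of $\pi_1(G)_\Gamma$. We obtain a homomorphism
\begin{equation}\label{Y to H1}
Y\longrightarrow\ker\bigl(H^1(F,S)\to H^1(F,G)\bigr).
\end{equation}
The target acts simply transitively on the set of $G(F)$-conjugacy classes in the stable class of $\delta$.

View $\delta$ as a $\theta$-twisted automorphism of the trivial $G$-bundle on the Fargues--Fontaine curve. By Lemma \ref{fixed points}, the modifications that it preserves are indexed by $\lambda\in X_*(S)$. Each is induced from a modification of the trivial $S^\circ$-bundle. We choose the sign of the indexing so that the kernel of $T_V$ has local term $\Tr(\theta,V_\lambda)$ at the modification indexed by $\lambda$.

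The modified $S^\circ$-bundle has class $\pm\lambda$ in $B(S^\circ)=X_*(S)_\Gamma$, where the sign depends only on conventions. If $\lambda\in Y$, this bundle comes from a torsor over $F$ that becomes trivial as a $G$-torsor. So there is $g\in G(\ol F)$ such that $g^{-1}\sigma(g)\in S^\circ$ is a cocycle representing it. The modified $G$-bundle is then trivial, and its twisted automorphism is
\[
\delta_\lambda=g\delta g^{-1}\in\wt G_e .
\]
Up to the sign just mentioned, $\delta\mapsto\delta_\lambda$ is the action of $Y$ given by \eqref{Y to H1}.

\subsection{The character formula}

\begin{thm}\label{character formula}
Let $\Pi$ be a finite length $\ol\Q_\ell$-representation of $G^+(F)$ that admits an invariant admissible lattice. For $V\in\Cal R$ and $\delta\in\wt G_e$ we have
\[
\Theta_{T_V\Pi}(\delta)=\sum_{\lambda\in Y}\Tr(\theta,V_\lambda)\,\Theta_\Pi(\delta_\lambda).
\]
\end{thm}

\begin{proof}
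Choose lattices in $\Pi$ and $V$ over the ring of integers $\Cal O$ of a finite extension of $\Q_\ell$. The integral form of $T_V\Pi$ is ULA, so its invariants under open pro-$p$ subgroups are perfect complexes. Its formation commutes with change of coefficients. It therefore suffices to prove the corresponding identity of trace distributions over $\Lambda=\Cal O/\ell^k$ for every $k$.

Put $\Cal X=[\Bun_G/\langle\theta\rangle]$. It contains $[*/G^+(F)]$ as an open substack. Let $A$ be the extension by zero of $\Pi$, which is ULA \cite[V.7]{FS}. Restricting a bundle to a finite neighborhood of the leg gives a map $\Cal X\to[*/L]$.

The bounded Hecke stack, divided by $\theta$, is
\[
\Cal Y=\Cal X\times_{[*/L]}[Q/L].
\]
It has two projections $h_1,h_2\co\Cal Y\to\Cal X$, where $h_1$ is the evident one and $h_2$ is proper. The complex $T_V\Pi$ is the restriction of $h_{2*}(A\boxtimes\Cal S_V)$ to $[*/G^+(F)]$. By Theorem \ref{HKW facts}(1) and (2), its trace distribution is the restriction of $\In(h_2)_*\cc(A\boxtimes\Cal S_V)$.

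We compute this near $\delta$. The centralizer of $\delta$ in $G^+(F)$ is the commutative group $S^+=S(F)\langle\delta\rangle$. For a small open neighborhood $U$ of $\delta$ in $S^\circ(F)\delta$, the stack
\[
\Cal U=U\times[*/S^+]
\]
is an open substack of $[G^+(F)/G^+(F)]\subset\In\Cal X$. By the Weyl integration formula, the invariant distribution given by a function $\Theta$ restricts on $\Cal U$ to $|D|\,\Theta$ times the Haar class. Here $D$ is the Weyl discriminant. The Haar class is a Haar measure on $U\subset S^+$ tensored with the inverse of that Haar measure.

By \S\ref{subsec: modifications}, the part of $\In(h_2)^{-1}(\Cal U)$ on which $\Cal S_V$ can be nonzero is a finite disjoint union of copies $\Cal U_\lambda$ of $\Cal U$, indexed by elements $\lambda\in Y$. The map $\In(h_1)$ sends $\Cal U_\lambda$ isomorphically onto the analogous chart at $\delta_\lambda$. This isomorphism is conjugation by an element of $G(\ol F)$, so it preserves $D$ and the Haar class.

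These charts lie over $L'$. By Lemma \ref{fixed points}, Theorem \ref{HKW facts}(3) applies to them. Together with Proposition \ref{local term}, it gives
\[
\cc(A\boxtimes\Cal S_V)|_{\Cal U_\lambda}=\Tr(\theta,V_\lambda)\cdot\In(h_1)^*\cc(A).
\]
Sum over $\lambda$, pass to the limit over $k$, invert $\ell$, and cancel $|D|$.
\end{proof}

\subsection{Diagonalization}
Let $\Cal C$ be the space of $G(F)$-conjugation invariant functions on $\wt G_e$. For $V\in\Cal R$ define an operator on $\Cal C$ by
\[
(t_V\Theta)(\delta)=\sum_{\lambda\in Y}\Tr(\theta,V_\lambda)\,\Theta(\delta_\lambda),
\]
and extend linearly to $v\in R$. The elements of $W^\theta$ have $\theta$-fixed representatives in $\wh G$. So the coefficients are $W^\theta$-invariant, and $t_V$ is independent of the identifications chosen.

Let $N$ be a common multiple of the orders of the finite subgroups of $\GL(X_*(T)^\theta)$. It kills every group $H^1(F,S^\circ)$, so $Y/NY$ acts on the conjugacy classes within each elliptic stable class. Decompose functions on that set into eigenfunctions, satisfying $\Theta(\delta_\lambda)=\kappa(\lambda)\Theta(\delta)$ with $\kappa\in\wh Y[N]$. Grouping the $\kappa$ into $W^\theta$-orbits gives a canonical decomposition
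\[
\Cal C=\bigoplus_{\fo\in\wh Y/W^\theta}\Cal C^{\fo},
\]
in which only finitely many summands are nonzero. We say that elements of $\Cal C^\fo$ have \emph{type} $\fo$.

A semisimple $\wt s\in\wh G\theta$ is $\wh G$-conjugate to some $s\theta$ with $s\in\wh T$. Let $\fo(\wt s)$ be the orbit of the image of $s$ in $\wh Y$.

\begin{lemma}\label{types}
The following hold.
\begin{enumerate}
\item The map $\wt s\mapsto\fo(\wt s)$ is a bijection from semisimple elements of $\wh G\theta$, modulo $\wh G$-conjugacy and multiplication by $Z(\wh G)^\Gamma$, onto $\wh Y/W^\theta$.
\item The operator $t_v$ acts on $\Cal C^{\fo(\wt s)}$ by the scalar $\Tr(\wt s,v)$.
\item For each $\fo$, the projection $\Cal C\to\Cal C^\fo$ equals $t_v$ for some $v\in R$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $s\in\wh T$ we have
\begin{equation}\label{twining}
\Tr(s\theta,V)=\sum_{\lambda\in Y}\Tr(\theta,V_\lambda)\,\lambda(s).
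\end{equation}
Let $\mu\in Y$ be dominant. The irreducible representation of $\wh G$ with highest weight $\mu$ extends to an object of $\Cal R$, with $\theta$ fixing the highest weight line. Its function \eqref{twining} is the $W^\theta$-orbit sum of $\mu$ plus a combination of orbit sums of smaller dominant weights. Hence the functions \eqref{twining} span $\CC[Y]^{W^\theta}$.

These functions separate orbits, so $\fo(\wt s)$ is well defined. The map in (1) is clearly surjective. It is injective because conjugation by $\wh T$ changes $s$ by an arbitrary element of $(1-\theta)\wh T$, and $W^\theta$ has $\theta$-fixed representatives.

Part (2) follows from \eqref{twining}. For (3), choose $v$ whose function equals $1$ at $\fo$ and $0$ at the other orbits in $\wh Y[N]$.
\end{proof}

\section{Comparison with the spectral action}\label{sec: spectral}

For a semisimple parameter $\varphi$, let $S_\varphi^+$ be its centralizer in $\wh G^+$. This is a reductive group containing $Z(\wh G)^\Gamma$.

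\begin{prop}\label{spectral}
Let $\Pi$ be a representation of $G^+(F)$ whose restriction to $G(F)$ is irreducible with parameter $\varphi$. If the character of $v\in R$ vanishes on $S_\varphi^+$, then $\Theta_{T_v\Pi}=0$.
\end{prop}

\begin{proof}
Restriction of representations is defined over $\Z$. So its kernel on $R$ is spanned by differences $[V]-[V']$ with $V\cong V'$ as representations of $S_\varphi^+$. It suffices to treat one such difference.

Let $X$ be a $\theta$-stable finite union of connected components of $Z^1(W_F,\wh G)$ that contains $\varphi$. It is an affine scheme of finite type with an action of $\wh G^+$. Since $\varphi$ is semisimple, its orbit $\wh G^+/S_\varphi^+$ is closed \cite[VIII.3]{FS}.

An $S^+_\varphi$-isomorphism $V\to V'$ is the same thing as an equivariant map from this orbit to the isomorphisms $V\to V'$. Because $\wh G^+$ is reductive, it extends to an equivariant map
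\[
a\co X\to\Hom(V,V').
\]
The locus where $a$ is not invertible is closed, invariant, and disjoint from the orbit of $\varphi$. So there is an invariant function $u$ that vanishes on this locus and has $u(\varphi)=1$. After replacing $u$ by a power, $a'=u\,a^{-1}$ is regular on $X$, and $a'a=u$ and $aa'=u$. Extend $a$, $a'$ and $u$ by zero to the other components.

By Theorem \ref{FS facts}(2), $a$ and $a'$ induce maps $T_V\Pi\to T_{V'}\Pi$ and $T_{V'}\Pi\to T_V\Pi$. The spectral action is canonically determined by the Hecke action, so $\theta$ carries the map induced by $a$ to the map induced by $\theta(a)$. Since $\theta(a)=a$, the map on cohomology is $G^+(F)$-equivariant.

Both composites are given by $u\in\fZ(G)$. Every irreducible $G(F)$-subquotient of the cohomology has parameter $\varphi$, so $u$ acts invertibly. Thus $T_V\Pi$ and $T_{V'}\Pi$ have isomorphic cohomology as representations of $G^+(F)$.
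\end{proof}

Let $\Cal C_\varphi\subset\Cal C$ be the space of restrictions to $\wt G_e$ of elements of $D(\wt G)_\varphi$.

\begin{thm}\label{elliptic theorem}
We have
\[
\Cal C_\varphi=\bigoplus_{\fo}\bigl(\Cal C_\varphi\cap\Cal C^\fo\bigr).
\]
If $\Cal C_\varphi\cap\Cal C^{\fo(\wt s)}\neq0$, then a $\wh G$-conjugate of $\wt s$ centralizes $\varphi$.
\end{thm}

\begin{proof}
Let $\Pi$ be as in Proposition \ref{spectral}, now with complex coefficients. We first choose $\ell$ so that $\Pi$ is integral.

The central character of the cuspidal support of $\Pi|_{G(F)}$ takes values in a group generated by roots of unity and finitely many complex numbers. Choose $\ell\ne p$ and an isomorphism $\CC\cong\ol\Q_\ell$ that sends these numbers to units. The cuspidal support is then integral, and so is $\Pi|_{G(F)}$ \cite[II.4]{Vig}. The sum of the $\theta$-translates of a lattice is $G^+(F)$-stable. By \cite{Sch}, this choice does not affect the spaces $D(\wt G)_\varphi$.

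Theorem \ref{character formula} now gives
\[
t_v\bigl(\Theta_\Pi|_{\wt G_e}\bigr)=\Theta_{T_v\Pi}|_{\wt G_e}\qquad\text{for all }v\in R.
\]
By \eqref{preserves}, $\Cal C_\varphi$ is stable under every $t_v$. The first assertion follows from Lemma \ref{types}(3).

Suppose that no $\wh G$-conjugate of $\wt s$ lies in $S_\varphi^+$. Then no $\wh G^+$-conjugate does, since $\wh G^+$ is generated by $\wh G$ and $\wt s$. By \cite[Proposition 3.2]{Segal}, the complexified representation ring of $S_\varphi^+/Z(\wh G)^\Gamma$ is a finite $R$-module. So the semisimple classes meeting this subgroup form a closed subset of $\operatorname{Spec}R$. That subset does not contain the class of $\wt s$, because $Z(\wh G)^\Gamma\subset S_\varphi^+$.

Choose $v\in R$ that vanishes on $S_\varphi^+$ and has $\Tr(\wt s,v)=1$. By Proposition \ref{spectral}, $t_v$ kills $\Cal C_\varphi$. By Lemma \ref{types}(2), it is the identity on $\Cal C^{\fo(\wt s)}$. The intersection is therefore zero.
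\end{proof}

\section{The Bernstein center and endoscopic transfer}\label{sec: proofs}

\subsection{Spectral transfer}
Let $E(\wt G)\subset D(\wt G)$ be the span of the elliptic tempered twisted characters of \cite[\S2.12]{Wal} and their twists by $\theta$-invariant positive characters of $G(F)$. It contains the twisted characters of the $\theta$-stable square-integrable representations. Let $I(\wt G)\subset D(\wt G)$ be the span of the characters induced from proper twisted Levi subsets. Up to conjugacy, these subsets are the $\wt M=M\theta$ with $M$ a $\theta$-stable standard Levi subgroup.

For an endoscopic datum, $E^{\mathrm{st}}(\bH)$ denotes the stable part of the analogous space of elliptic characters on $\bH$. Distributions are transferred by the transpose of $f\mapsto f^\bH$.

\begin{thm}[Arthur, M{\oe}glin--Waldspurger]\label{harmonic}
The following hold.
\begin{enumerate}
\item $D(\wt G)=E(\wt G)\oplus I(\wt G)$. Restriction to the regular elliptic set kills $I(\wt G)$ and is injective on $E(\wt G)$.
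\item $E(\wt G)$ is the sum of the transfers of the spaces $E^{\mathrm{st}}(\bH)$, as $\bH$ runs over the elliptic data.
\item A stable tempered virtual character of $\bH$ is a sum of characters induced from the spaces $E^{\mathrm{st}}$ of Levi subgroups. If all such characters vanish on a function, then its stable orbital integrals vanish.
\item Transfer commutes with normalized parabolic induction.
\end{enumerate}
\end{thm}

For (1) see \cite[\S\S2.12, 7.3]{Wal}, together with the twisted Langlands classification. Part (2) is \cite[XI.4]{MW}, part (3) follows from \cite[Theorems 6.1 and 6.2]{Art}, and part (4) is in \cite[I.3--I.4]{MW}. The tempered statements extend to the spaces above by twisting.

\subsection{Elliptic characters}

\begin{lemma}\label{type of transfer}
If $\bH$ is an elliptic datum attached to $\wt s$, then the transfer of any element of $E^{\mathrm{st}}(\bH)$ has type $\fo(\wt s)$ on $\wt G_e$.
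\end{lemma}

\begin{proof}
We may assume that $\wt s=s\theta$ with $s\in\wh T$. On a fixed stable class, a transfer is a linear combination of transfer factors $\Delta(\gamma,-)$.

By \cite[Theorem 5.1.D]{KS}, the ratio $\Delta(\gamma,\delta')/\Delta(\gamma,\delta)$ is a character of $\inv(\delta,\delta')$. On $H^1(F,S^\circ)$, this character is the Tate--Nakayama pairing with a $W^\theta$-conjugate of $s$, up to a sign fixed by conventions. So by \S\ref{subsec: modifications}, the transfer has type $\fo(s^\epsilon\theta)$. Here $\epsilon=\pm1$ is independent of $G$, $\theta$ and $\bH$.

We determine $\epsilon$ from a torus. Let $F'/F$ be cyclic of degree $3$, and let $T_0$ be its norm one torus. Take $G=\Res_{F'/F}T_0$, with $\theta$ a generator of the Galois group. Then $S=T_0$, and \eqref{Y to H1} is a surjection onto $H^1(F,T_0)=\Z/3$. The $\theta$-invariant characters of $G(F)$ separate twisted conjugacy classes. So one of them, say $\chi$, has a type $\kappa$ of order $3$.

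By Theorem \ref{elliptic theorem}, $\varphi_\chi$ is centralized by an element $s\theta$ with $s$ lifting $\kappa$. By our normalization of transfer factors, $\chi$ is a transfer from the datum attached to $s\theta$. Hence $\kappa=\kappa^\epsilon$, and so $\epsilon=1$.
\end{proof}

Let $E(\wt G)^\fo$ be the subspace of $E(\wt G)$ whose elements have type $\fo$ on $\wt G_e$.

\begin{prop}\label{elliptic packets}
The space $E(\wt G)^\fo$ is the sum of the transfers of $E^{\mathrm{st}}(\bH)$ over the elliptic data with $\fo(\wt s)=\fo$. Moreover
\[
E(\wt G)=\bigoplus_{\fo,\varphi}E(\wt G)^\fo\cap D(\wt G)_\varphi .
\]
The summand indexed by $(\fo(\wt s),\varphi)$ is zero unless a conjugate of $\wt s$ centralizes $\varphi$.
\end{prop}

\begin{proof}
The set $\wt G_e$ is dense in the regular elliptic set, so $E(\wt G)$ injects into $\Cal C$. The first assertion then follows from Theorem \ref{harmonic}(2) and Lemma \ref{type of transfer}.

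Each standard generator of $E(\wt G)$ involves only constituents of one representation induced from an irreducible representation. The same is true for $I(\wt G)$. By Theorem \ref{FS facts}(3), both spaces are direct sums of their intersections with the $D(\wt G)_\varphi$.

By Theorem \ref{harmonic}(1), restriction is therefore an isomorphism
\[
E(\wt G)\cap D(\wt G)_\varphi\xrightarrow{\ \sim\ }\Cal C_\varphi .
\]
The remaining assertions follow from Theorem \ref{elliptic theorem}.
\end{proof}

\subsection{Arbitrary characters}
Fix a semisimple $\wt s\in\wh G\theta$. Consider the stable characters of a datum attached to $\wt s$ that are induced from the spaces $E^{\mathrm{st}}$ of its Levi subgroups. Let $D^{\wt s}$ be the span of their transfers, over all such data. By Theorem \ref{harmonic}(3),
\begin{equation}\label{density}
f^\bH=0\text{ for all $\bH$ attached to $\wt s$}\quad\Longleftrightarrow\quad\Theta(f)=0\text{ for all }\Theta\in D^{\wt s}.
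\end{equation}

\begin{prop}\label{all characters}
We have $D^{\wt s}=\bigoplus_\varphi D^{\wt s}\cap D(\wt G)_\varphi$, where $\varphi$ runs over the parameters centralized by a conjugate of $\wt s$.
\end{prop}

\begin{proof}
We claim that
\begin{equation}\label{levi sum}
D^{\wt s}=\sum_{(M,\wt s')}\Ind_{\wt M}^{\wt G}E(\wt M)^{\fo_M(\wt s')}.
\end{equation}
Here $M$ runs over the $\theta$-stable standard Levi subgroups, $\wt s'$ runs over the conjugates of $\wt s$ lying in $\wh M\theta$, and $\fo_M$ is the invariant of Lemma \ref{types} for $M$.

We use the correspondence between Levi subgroups in \cite[I.3]{MW}. Every dual Levi subset is relevant, since $G$ is quasi-split and $\theta$ is pinned. After conjugation, a Levi subgroup of a datum attached to $\wt s$ becomes an elliptic datum of some $\wt M$, attached to some $\wt s'$. Theorem \ref{harmonic}(4) and Proposition \ref{elliptic packets} give the inclusion $\subset$ in \eqref{levi sum}.

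Conversely, take an elliptic datum of $\wt M$ with invariant $\fo_M(\wt s')$, given by a subgroup $\Cal M'\subset{}^LM$. Conjugating by $\wh M$, or multiplying the semisimple element by $Z(\wh M)^\Gamma$, gives an equivalent datum. So by Lemma \ref{types}(1) we may assume that it is attached to $\wt s'$ itself. Then $\Cal M'\cdot\wh G^\circ_{\wt s'}$ is a datum of $\wt G$ attached to $\wt s'$, and it has the given datum as a Levi subgroup. This gives the inclusion $\supset$.

Apply Proposition \ref{elliptic packets} to $\wt M$. The space $E(\wt M)^{\fo_M(\wt s')}$ is spanned by elements with a single parameter $\varphi_M$, which is centralized by an $\wh M$-conjugate of $\wt s'$. By Theorem \ref{FS facts}(3), inducing such an element gives an element of $D(\wt G)_\varphi$, where $\varphi$ is the composite of $\varphi_M$ with ${}^LM\subset{}^LG$. The proposition now follows from \eqref{levi sum}.
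\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{density} and Proposition \ref{all characters}, it suffices to show that $\Theta(z*f)=0$ for $\Theta\in D^{\wt s}\cap D(\wt G)_\varphi$, where a conjugate of $\wt s$ centralizes $\varphi$. By \eqref{center acts},
\[
\Theta(z*f)=z(\varphi)\,\Theta(f).
\]
The second factor vanishes under assumption (1), by \eqref{density}. The first factor vanishes under assumption (2).
\end{proof}

\begin{lemma}\label{connected}
If $Z$ and $Z^\theta$ are connected, then $\wh G_{\wt s}$ is connected for every semisimple $\wt s\in\wh G\theta$.
\end{lemma}

\begin{proof}
We first note a fact about a torus $A$ with an action of $\theta$. The group $A^\theta$ is connected if and only if the Tate cohomology group $\wh H^{-1}(\langle\theta\rangle,X^*(A))$ vanishes. By duality and periodicity, this is equivalent to the same condition for $X_*(A)$. So $A^\theta$ is connected if and only if $\wh A^\theta$ is.

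Since $Z$ is connected, $\wh G_{\mathrm{der}}$ is simply connected and $\wh G/\wh G_{\mathrm{der}}=\wh Z$. The map $\wh G_{\wt s}\to\wh Z^\theta$ is surjective on Lie algebras, because $\wt s$ acts semisimply. Its target is connected by the first paragraph, so it is surjective. Its kernel is connected by \cite[Theorem 8.1]{St}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor action}]
By Lemma \ref{connected}, $\bH$ is the only datum attached to $\wt s$, and $\Cal H$ is the full centralizer of $\wt s$ in ${}^LG$. Theorem \ref{main}(1) shows that $f^\bH\mapsto(z*f)^\bH$ is well defined. Theorem \ref{main}(2) shows that it depends only on $b(z)$. The last assertion follows from Theorem \ref{harmonic}(3) and Proposition \ref{all characters}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor stable}]
By the first paragraph of the proof of Lemma \ref{connected}, $\wh T^\theta$ is connected. Hence so is $\wh G^\theta=\wh T^\theta\cdot(\wh G^\theta)^\circ$. The only datum attached to $\wt s=\theta$ is therefore the principal one, with $\Cal H=\wh G^\theta\rtimes W_F$.

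Every strongly regular element of $\wt G(F)$ has a norm in this endoscopic group \cite[\S3.3]{KS}. The centralizers are tori and $s=1$, so the transfer factor is constant on stable classes. Thus $f$ is unstable if and only if $f^\bH=0$. Now apply Theorem \ref{main}(1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor descent}]
Put $\varphi=\varphi_\pi$. The twisted character $\Theta$ of $\pi$ is a nonzero element of $E(\wt G)\cap D(\wt G)_\varphi$. By Proposition \ref{elliptic packets}, $S_\varphi^+\cap\wh G\theta$ contains a semisimple element $\wt s_0$. By hypothesis this intersection is the single coset $Z(\wh G)^\Gamma\wt s_0$.

So the same proposition shows that $\Theta$ has the single type $\fo(\wt s_0)$, and is a transfer from elliptic data with this invariant. By Lemmas \ref{types}(1) and \ref{connected}, there is only one such datum $\bH_0$ up to equivalence. Since $\pi$ has unitary central character, the stable character can be taken tempered. Thus $\bH_0$ satisfies (1).

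Condition (1) implies (2) by Corollary \ref{cor action}. Finally, suppose that a datum attached to $\wt s$ satisfies (2). Then a conjugate of $\wt s$ lies in $S^+_\varphi$, so $\fo(\wt s)=\fo(\wt s_0)$, and the datum is equivalent to $\bH_0$.
\end{proof}

\end{document}
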